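\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{prob}[theo]{Problem}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\geo}{geo}
\DeclareMathOperator{\arsinh}{arsinh}
\def\E{\mathbb E}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Limit sets as Martin boundaries of random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We realize the limit set of a non-elementary discrete group of isometries of a Gromov hyperbolic space as the Martin boundary of a symmetric random walk with exponential moments. The only hypothesis is a doubly exponential bound on the growth of orbits. Its rate is optimal, and it always holds in pinched negative curvature.
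\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A discrete group of isometries of a negatively curved space is compactified by its limit set.
It is also compactified by the Martin boundary of any of its transient random walks.
The second compactification depends on the walk, and we ask whether the walk can be chosen so that the two agree.

Let $(H,\rho)$ be a proper, geodesic, and Gromov hyperbolic space with origin $o$.
Let $\Gamma$ be a \emph{discrete group} on $H$, that is, a group acting properly discontinuously by isometries.
We always assume that $\Gamma$ is \emph{non-elementary}: its limit set $\Lambda_\Gamma\subseteq\partial_{\geo}H$ has more than two points.
An irreducible random walk $\mu$ on $\Gamma$ has Green kernel $g=\sum_{n\ge0}\mu^n$ and Martin kernel $k(x,y)=g(x,y)/g(e,y)$.
We say that \emph{$\mu$ has Martin boundary $\Lambda_\Gamma$} if the identity of $\Gamma$ extends to a homeomorphism from $\Gamma\cup\Lambda_\Gamma$ onto the Martin compactification.
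Such a homeomorphism is necessarily equivariant.

For convex cocompact groups, finitely supported irreducible walks have this property, by the work of Ancona \cite{An1}.
For groups with cusps, the Martin boundary of such a walk is larger in general \cite{DGGP,GGPY}, and long jumps are needed.
These have to be chosen with care: Gou\"ezel \cite{Gou} showed that exponential moments allow pathological Martin boundaries even on hyperbolic groups.
Suitable walks were found by Ballmann and Ledrappier \cite{BL} for lattices in pinched negative curvature, and by Nandi \cite{Na} for groups which are hyperbolic relative to virtually nilpotent subgroups.

Our starting point is the main theorem of Ballmann, Nandi, and Polymerakis \cite{BNP}.
It concerns Hadamard manifolds $H$ of pinched negative curvature.
It requires that $M=\Gamma\backslash H$ is $\lambda_0$-recurrent, and that $\lambda_0(M)<\lambda_0(H)$ or $H$ is symmetric.
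Discretizing a diffusion, they obtain a symmetric random walk with Martin boundary $\Lambda_\Gamma$.
If $M$ has a square-integrable ground state, they also get finite first moment and finite entropy.
On symmetric spaces, this covers the groups of divergence type whose critical exponent is at least half the volume entropy.

We show that the existence of such a walk requires none of these hypotheses, and we determine how fast orbits may grow.
Let $N(R)$ be the number of $x\in\Gamma$ with $\rho(o,xo)\le R$, and set
\begin{align*}
 \gamma(\Gamma)=\limsup_{R\to\infty}\frac1R\ln\ln N(R).
\end{align*}
Note the double logarithm: $\gamma(\Gamma)=0$ whenever the critical exponent $\delta(\Gamma)$ is finite.
Write $(xy)_p$ for the Gromov product.
Let $\beta(H)$ be the supremum of all $\beta>0$ for which there is a $c_0>0$ such that
\begin{align}\label{chain}
 \sum_{i=1}^n e^{-\beta(z_{i-1}z_i)_p}\ge c_0e^{-\beta(z_0z_n)_p}
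\end{align}
for all $n\ge1$ and $p,z_0,\dots,z_n\in H$; compare \cite{BF}.
The usual construction of visual metrics shows that $\beta(H)>0$ \cite[Section 5]{Va}.
In CAT$(-1)$ spaces, \eqref{chain} holds with $\beta=c_0=1$ \cite{NS}.

\begin{theo}\label{main}
Suppose that $\gamma(\Gamma)<\beta(H)/2$, and let $\alpha>0$.
Then $\Gamma$ carries a symmetric random walk $\mu$ with Martin boundary $\Lambda_\Gamma$, full support, finite entropy, and
$\sum_{x\in\Gamma}\mu(e,x)e^{\alpha\rho(o,xo)}<\infty$.
\end{theo}

For CAT$(-1)$ spaces, the condition $\gamma(\Gamma)<1/2$ is therefore sufficient.
The constant cannot be improved, and the inequality has to be strict.

\begin{propo}\label{sharp}
There is a finitely generated discrete group $\Gamma$ on a proper CAT$(-1)$ space $H$ such that $\gamma(\Gamma)=\beta(H)/2=1/2$ and no irreducible random walk on $\Gamma$, symmetric or not, has Martin boundary $\Lambda_\Gamma$.
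\end{propo}

In pinched negative curvature, $\delta(\Gamma)$ is finite by volume comparison.

\begin{coro}\label{pinched}
The conclusion of Theorem \ref{main} holds for every non-elementary discrete group on a Hadamard manifold of pinched negative curvature.
\end{coro}

This includes groups of convergence type and infinitely generated groups.
In contrast to \cite{BNP}, we do not prescribe the Martin kernels, and our walks do not come from a diffusion.

By Dahmani and Yaman \cite{DY}, a group which is hyperbolic relative to finitely generated virtually nilpotent subgroups acts geometrically finitely on a proper geodesic hyperbolic space of bounded geometry.
Its orbits there grow at most exponentially, and so do those of its subgroups.

\begin{coro}\label{relhyp}
Let $\Gamma$ be finitely generated, non-elementary, and hyperbolic relative to finitely generated virtually nilpotent subgroups.
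Then every non-elementary subgroup $\Gamma'$ carries a symmetric random walk with Martin boundary $\Lambda_{\Gamma'}$.
For every infinite normal subgroup, this is the whole Bowditch boundary of $\Gamma$.
\end{coro}

In \cite{BNP}, this is proved for normal subgroups which meet the maximal parabolic subgroups in finite index and have quotient virtually $\Z^d$, $d\le2$.

In the situation of Corollary \ref{pinched}, the walk can be written down explicitly.
Denote the Poincar\'e series by $P(p,s)=\sum_{x\in\Gamma}e^{-s\rho(p,xo)}$.

\begin{theo}\label{poincare}
Suppose that $H$ is CAT$(-1)$ and that $P(o,s)<\infty$.
Then the random walk $\mu(x,y)=e^{-s\rho(xo,yo)}/P(o,s)$ has Martin boundary $\Lambda_\Gamma$.
Let $(p_t)$ be the ray from $o$ to $\xi\in\Lambda_\Gamma$.
Then $k(.,\xi)$ is a minimal harmonic function if
\begin{align*}
 \int_0^\infty P(p_t,2s)\,dt=\infty,
\end{align*}
and it is a potential otherwise.
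\end{theo}

The problem of characterizing the harmonic boundary points is raised in \cite{BNP} for the walks considered there.
Theorem \ref{poincare} solves it for the present ones, by an analog of Beurling's criterion in the disc \cite{Be}.

Theorem \ref{main} gives the optimal growth rate, but it does not characterize the actions whose limit sets are Martin boundaries.
At the critical rate, our arguments leave the following open.

\begin{prob}
Is $\ln N(R)=o(e^{R/2})$ sufficient on CAT$(-1)$ spaces?
\end{prob}

\subsection{Structure of the article}
The walk in Theorem \ref{main} is proportional to $e^{-f}$, where $f$ is a weighted distance which charges a geodesic more when it is far from the orbit.
We construct $f$ in Sections \ref{sechyp} and \ref{secdist}.
A random cutting procedure makes its Busemann functions continuous; for hyperbolic groups, Mineyev \cite{Mi} achieved this by other means.
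In Section \ref{secanc}, we prove Ancona inequalities by counting the steps needed to go around a point, an idea from \cite{Gou,GGPY}.
Their constants deteriorate far from the orbit, and we compensate by showing that the walk crosses such regions in one jump.
The Martin boundary is identified in Section \ref{secmar}, along the lines of Ancona's scheme \cite{An}.
Sections \ref{secharm} and \ref{secsharp} contain the proofs of Theorem \ref{poincare} and Proposition \ref{sharp}.

\subsection{Conventions}
We write $X$ for $\Gamma$, viewed as a state space.
In geometric expressions, $x\in X$ stands for $xo$, and the neutral element is written as $o$.
Our transition probabilities depend only on these points, so that our walks descend to the orbit.
The \emph{depth} of $p\in H$ is $h(p)=\rho(p,\Gamma o)$.

The letters $c,C$ denote positive constants, which may change from line to line but do not depend on the points under consideration.
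We write $u\asymp v$ for $cv\le u\le Cv$.
Terms $O(1)$ are bounded in terms of $H$ alone.

\section{Gromov hyperbolic spaces}\label{sechyp}

Fix $\kappa\ge0$ such that $(xy)_p\ge\min\{(xz)_p,(zy)_p\}-\kappa$ for all points of $H$.
The following facts follow from approximation by trees \cite[Chapter 2]{GH}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{h1} $0\le\rho(p,[x,y])-(xy)_p\le O(1)$.
\item\label{h2} Every triangle $(x,y,z)$ has a \emph{center} $m$ within distance $O(1)$ of its three sides, where $m=z$ if $z\in[x,y]$. For all $p\in H$,
\begin{align*}
 \rho(p,m)&\le\max\{(xy)_p,(xz)_p,(zy)_p\}+O(1),\\
 \rho(p,[z,m])&\le\max\{(xz)_p,(zy)_p\}+O(1).
\end{align*}
\end{enumerate}
Given $\xi\in\partial_{\geo}H$, we denote by $(p_t)_{t\ge0}$ a geodesic ray from $o$ to $\xi$ and choose $\tau(z)\in\N_0$ minimizing $\rho(z,p_{\tau(z)})$.
Then $z\to\xi$ if and only if $\tau(z)\to\infty$.
Moreover, for some $T_0=T_0(H)$,
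\begin{enumerate}[label=(H\arabic*),resume]
\item\label{h3} $\rho(z,p_t)=\rho(z,p_{\tau(z)})+|t-\tau(z)|+O(1)$;
\item\label{h4} $(xy)_{p_t}\le T_0$ if $\tau(x)\le t\le\tau(y)$ and $\tau(y)-\tau(x)\ge T_0$;
\item\label{h5} $(xx')_{p_t}\ge T-O(1)$ if $\tau(x),\tau(x')$ are both $\le t-T$ or both $\ge t+T$.
\end{enumerate}

\subsection{Sparse sets}
Fix $\beta$ and $c_0$ as in \eqref{chain}, a number $0<a<\beta$, and $\theta>0$ with $3\theta\le\beta-a$ and $20\theta<\beta$.
Call a finite set $S\subseteq H$ \emph{sparse} if $|B|\le e^{\theta\diam B}$ for all non-empty $B\subseteq S$.
A ball of radius $R$ contains at most $e^{2\theta R}$ points of a sparse set $S$.
Hence, for $b>2\theta$ and $q\in H$,
\begin{align}\label{sum}
 \sum_{p\in S}e^{-b\rho(p,q)}\le C_be^{-(b-2\theta)\rho(q,S)}.
\end{align}

\begin{lem}\label{glue}
There is an $R_0\ge1$ with the following property.
Let $q$ divide a geodesic segment into $\sigma_1$ and $\sigma_2$.
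Let $S_1,S_2$ be sparse sets with $\rho(p,q)\ge\max\{R_0,10\rho(p,\sigma_i)\}$ for all $p\in S_i$.
Then $S_1$ and $S_2$ are disjoint, and their union is sparse.
\end{lem}

\begin{proof}
For $p\in S_1$ and $p'\in S_2$, the triangle inequality gives $\rho(p,p')\ge\frac45(\rho(p,q)+\rho(p',q))$.
Let $B\subseteq S_1\cup S_2$ meet both sets, and let $R=\max_{p\in B}\rho(p,q)\ge R_0$.
Then $\diam B\ge4R/5$.
Since $B$ is covered by $CR$ balls of radius $R/10+1$, we have $|B|\le CRe^{\theta R/5}\le e^{4\theta R/5}$ if $R_0$ is large.
\end{proof}

\subsection{Length inside a set}
Let $d_p(x,y)$ be the infimum of the left side of \eqref{chain} over all chains from $x$ to $y$.
Then $d_p$ is symmetric, satisfies the triangle inequality, and $c_0e^{-\beta(xy)_p}\le d_p(x,y)\le e^{-\beta(xy)_p}$.
For $0<\ve\le c_0/2$, set $d_p^\ve=\max\{d_p-\ve,0\}$.
By \ref{h1}, there is an $r=r(\ve)$ such that $d^\ve_p(x,y)=0$ unless $\rho(p,[x,y])\le r$.
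For $E\subseteq H$, define
\begin{align*}
 F_E(x,y)=\sup\Big\{\sum_{p\in S}d_p^\ve(x,y)\Bigm| S\subseteq E\text{ sparse}\Big\}.
\end{align*}
For a function $F$ of two points, write
\begin{align*}
 \Delta F=F(x,y)-F(x',y)-F(x,y')+F(x',y').
\end{align*}

\begin{lem}\label{FE}
There are $C$, independent of $\ve$ and $E$, and $L=L(\ve)\ge1$ such that the following assertions hold for $F=F_E$.
\begin{enumerate}
\item\label{f1} $F(x,x)\le Ce^{-a\rho(x,E)}$ and $|F(x,y)-F(x',y)|\le Ce^{\beta\rho(x,x')-a\rho(x,E)}$.
\item\label{f2} $F(x,y)\le F(x,z)+F(z,y)+C\ve^{\theta/\beta}e^{-a\rho(m,E)}$, where $m$ is the center of $(x,y,z)$.
\item\label{f3} $F(x,q)+F(q,y)\le F(x,y)+C$ for $q\in[x,y]$. If $\rho(q,E)\ge L$, then $C$ may be replaced by $Ce^{-a\rho(q,E)}$.
\item\label{f4} If $\rho(q,E)\ge L$, $(xy)_q\le T_0$, and $(xx')_q,(yy')_q\ge T>T_0+2\kappa$, then $|\Delta F|\le Ce^{-\beta T}$.
\end{enumerate}
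\end{lem}

\begin{proof}
We have $|d^\ve_p(x,y)-d^\ve_p(x',y)|\le d_p(x,x')\le e^{\beta\rho(x,x')-\beta\rho(p,x)}$.
Thus \eqref{f1} follows from \eqref{sum}.
For \eqref{f2}, note that $d_p^\ve(x,y)-d_p^\ve(x,z)-d_p^\ve(z,y)$ is at most
\begin{align*}
 \min\{\ve,d_p(x,y),d_p(x,z),d_p(z,y)\}\le C\ve^{\theta/\beta}e^{-(\beta-\theta)\rho(p,m)},
\end{align*}
by \ref{h2}, and apply \eqref{sum} again.

For \eqref{f3}, let $q$ divide $[x,y]$ into $\sigma_1$ and $\sigma_2$, and let $S_i\subseteq E$ be sparse and within distance $r$ of $\sigma_i$.
Delete the points which violate the hypothesis of Lemma \ref{glue}.
Each of them contributes at most $Ce^{-\beta\rho(p,q)/10}$ to the respective sum, so that we lose at most $C$.
No point is deleted if $\rho(q,E)\ge10r+R_0$.
The remaining points form a sparse set, which we use for $F(x,y)$.
For $p\in S_1$, \ref{h2} gives
\begin{align*}
 d^\ve_p(x,q)-d^\ve_p(x,y)\le\min\{d_p(x,q),d_p(q,y)\}\le Ce^{-\beta\rho(p,q)},
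\end{align*}
and similarly for $S_2$.
These errors add up to at most $Ce^{-a\rho(q,E)}$.

For \eqref{f4}, let $E^-=\{p\in E\mid(px)_q>T_0+\kappa\}$ and $E^+=E\setminus E^-$.
Let $x^*\in\{x,x'\}$ and $y^*\in\{y,y'\}$.
Then $(x^*y^*)_q\le T_0+2\kappa$, so that some $q^*\in[x^*,y^*]$ is within distance $O(1)$ of $q$.
A point $p\in E$ within distance $r$ of $[x^*,q^*]$ has $(px^*)_q\ge L-2r-O(1)$ and hence lies in $E^-$ if $L$ is large.
In the same way, a point $p\in E$ within distance $r$ of $[q^*,y^*]$ has $(py)_q>T_0+\kappa$ and hence lies in $E^+$.
For large $L$, Lemma \ref{glue} now gives the exact splitting
\begin{align*}
 F_E(x^*,y^*)=F_{E^-}(x^*,y^*)+F_{E^+}(x^*,y^*).
\end{align*}
For $p\in E^+$, both $(px)_q$ and $(px')_q$ are at most $T_0+2\kappa$, and therefore
\begin{align*}
 (xx')_p=\rho(p,q)+(xx')_q-(px)_q-(px')_q\ge\rho(p,q)+T-O(1).
\end{align*}
By \eqref{sum}, $|F_{E^+}(x,y^*)-F_{E^+}(x',y^*)|\le Ce^{-\beta T}$.
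The same argument applies to $E^-$ and $y,y'$.
\end{proof}

We record two consequences of \eqref{f1}--\eqref{f3}.
With $C_1$ independent of $\ve$,
\begin{align}\label{gain}
 F_E(x,z)+F_E(z,y)-F_E(x,y)\ge2F_E(z,m)-C_1.
\end{align}
With $C_T$ depending also on $\ve$, we have, whenever $(xy)_p\le T$,
\begin{align}\label{add}
 |F_E(x,p)+F_E(p,y)-F_E(x,y)|\le C_Te^{-a\rho(p,E)}.
\end{align}

\section{Weighted distances}\label{secdist}

Assume that $\gamma(\Gamma)<\beta(H)/2$.
Choose $\beta$ as in \eqref{chain} and numbers
\begin{align*}
 2\gamma(\Gamma)<\eta_-<\eta<\eta_+<a<\beta,\qquad\eta_\pm=\eta\pm\sigma.
\end{align*}
Fix an integer $W$ with $c_0\theta W/2\ge C_1+1$.
The parameter $\ve$, and with it $L$, will be fixed in the proof of Proposition \ref{dist}.

\subsection{Random cuts}
For $n\in\N_0$, set $R_n=n+W+2L$ and $\pi_n=1/(2N(2R_n))$.
Mark the elements of $X$ independently with probability $\pi_n$.
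Let $E_n$ be the slab $\{n\le h\le n+W\}$ with the open $R_n$-balls about the marked elements removed, and set
\begin{align*}
 F_n(x,y)=\E[F_{E_n}(x,y)].
\end{align*}
The random variable on the right depends on finitely many marks only, and $F_n$ is symmetric and $\Gamma$-invariant.

Each point of the slab belongs to $E_n$ with probability at least $1/2$.
Points of $[x,y]$ with spacing $1/\theta$ form a sparse set, and $d_p^\ve(x,y)\ge c_0/2$ for each of them.
Averaging over the shifts of such a progression, we get
\begin{align}\label{lower}
 F_n(x,y)\ge\frac{c_0\theta}4\,\operatorname{length}\big([x,y]\cap\{n\le h\le n+W\}\big).
\end{align}

Call $q$ an \emph{$n$-cut} if $\rho(q,E_n)\ge L$.
This is always the case if $h(q)\notin[n-L,n+W+L]$.
Otherwise it is the case if an element of $X$ nearest to $q$ is marked.
Consider points with spacing $2R_n$ on a geodesic segment $J$ of length $\ell$.
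If none of them is of the first kind, their nearest elements are distinct.
Hence the probability $Q_n(J)$ that $J$ contains no $n$-cut satisfies
\begin{align}\label{nocut}
 Q_n(J)\le\exp(-\pi_n\ell/(2R_n)).
\end{align}

Given a ray $(p_t)$, say that $x,x'$ and $y,y'$ are \emph{separated by $[t_0,t_1]$} if $\tau(x),\tau(x')\le t_0$ and $\tau(y),\tau(y')\ge t_1$.
In this case, let $T$ be large and $J$ a segment of the ray with parameters in $[t_0+T,t_1-T]$.
Applying \eqref{add} at $p_{t_0}$, and Lemma \ref{FE}\eqref{f4} at a cut, we obtain from \ref{h4} and \ref{h5} that
\begin{align}\label{cross}
 |\Delta F_n|\le C\min\big\{e^{-a|h(p_{t_0})-n|},\,e^{-\beta T}+Q_n(J)\big\}.
\end{align}

\subsection{Summing over the slabs}
Call a positive sequence $\phi=(\phi_n)_{n\ge0}$ \emph{admissible} if $1\le\phi_{n+1}/\phi_n\le e^{\eta_+}$.
Write $\phi(p)=\phi_{\lfloor h(p)\rfloor}$ and set
\begin{align*}
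 f_\phi(x,y)=\phi(x)+\phi(y)+\sum_{n\ge0}\phi_nF_n(x,y).
\end{align*}
This is additive and monotone in $\phi$.
Since $\eta_+<a$ and $\rho(p,E_n)\ge|h(p)-n|-W$, we have, with $C$ independent of $\ve$,
\begin{align}\label{levels}
 \sum_n\phi_ne^{-a\rho(p,E_n)}\le C\phi(p).
\end{align}

\begin{prop}\label{dist}
If $\ve$ is small enough, then $f=f_\phi$ satisfies the triangle inequality for every admissible $\phi$.
Moreover, with constants independent of $\phi$,
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item\label{w1} $f(x,y)\asymp\phi(x)+\int_{[x,y]}\phi$;
\item\label{w2} $f(x,p)+f(p,y)\le f(x,y)+C_T\phi(p)$ if $(xy)_p\le T$;
\item\label{w3} $f(x,y)-f(o,y)$ has a finite limit as $y\to\xi\in\partial_{\geo}H$;
\item\label{w4} $f(x,z)+f(z,y)\ge f(x,y)+c_T\phi(p)$ if $(xz)_p,(zy)_p\le T$.
\end{enumerate}
\end{prop}

\begin{proof}
We start with \ref{w4}, which for $p=z$ contains the triangle inequality.
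Write
\begin{align*}
 f(x,z)+f(z,y)-f(x,y)=2\phi(z)+\sum\nolimits_n\phi_nD_n,
\end{align*}
where $D_n=F_n(x,z)+F_n(z,y)-F_n(x,y)$.
Let $j$ be the integer part of the maximal depth on $[z,m]$.
By Lemma \ref{FE}\eqref{f2} and \eqref{levels}, the negative terms add up to at least $-C\ve^{\theta/\beta}\phi_j$.
If $h(z)\le j-W$, then $[z,m]$ crosses the slab with $n=j-W$, and $D_n\ge1$ by \eqref{gain}, \eqref{lower}, and the choice of $W$.
Otherwise $\phi(z)\ge e^{-\eta_+W}\phi_j$.
In both cases, one of the terms is at least $e^{-\eta_+W}\phi_j$.
Since $C$ and $W$ do not depend on $\ve$, we can fix $\ve$ so that the whole sum is at least $c\phi_j$.
By \ref{h2}, $\phi(p)\le C_T\phi_j$, and \ref{w4} follows.

The lower bound in \ref{w1} comes from \eqref{lower}.
The upper bound comes from Lemma \ref{FE}\eqref{f1}, applied in unit steps along $[x,y]$, and \eqref{levels}.
Assertion \ref{w2} follows from \eqref{add} and \eqref{levels}.

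For \ref{w3}, apply \eqref{cross} with $x'=o$, $t_0=\tau(x)$, and $J$ the middle third of $[t_0,t_1]$.
By \eqref{nocut} and dominated convergence, $\Delta f=\sum\phi_n\Delta F_n\to0$ as $t_1\to\infty$, uniformly in $y,y'$.
\end{proof}

The growth hypothesis enters through the next two lemmas.

\begin{lem}\label{summable}
Let $\phi^*_n=Ae^{\eta_-n}/4$.
If $A$ is large, then $\sum_{x\in X}e^{-f_{\phi^*}(o,x)}<\infty$.
\end{lem}

\begin{proof}
Divide $[o,x]$ by points $q_i$ into $n=\max\{1,\lceil\rho(o,x)\rceil\}$ equal parts.
Choose $x_i\in X$ nearest to $q_i$, with $x_0=o$ and $x_n=x$.
Then $\rho(x_{i-1},x_i)\le2h(q_i)+2$, and \ref{w1} yields
\begin{align*}
 f_{\phi^*}(o,x)\ge cA\sum\nolimits_ie^{\eta_-\rho(x_{i-1},x_i)/2}.
\end{align*}
Hence our sum is at most $\sum_{n\ge1}Z^n$, where $Z=\sum_{x}\exp(-cAe^{\eta_-\rho(o,x)/2})$.
Since $\eta_-/2>\gamma(\Gamma)$, $Z$ is finite and tends to $0$ as $A\to\infty$.
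\end{proof}

From now on, $A$ is as in Lemma \ref{summable} and $\phi_n=Ae^{\eta n}$.
Set $\Phi=e^{\eta h}$.

\begin{lem}\label{window}
Suppose that $h(p_t)\to\infty$.
Then there is a sequence of intervals $[t_0,t_1]$ with $t_0\to\infty$ such that
\begin{enumerate}
\item\label{wi1} $|\Delta f_\phi|\le C$ whenever $x,x'$ and $y,y'$ are separated by $[t_0,t_1]$;
\item\label{wi2} $\sum_{t\in\N\cap[t_0,t_1]}e^{-\nu\Phi(p_t)}\to0$ for every $\nu>0$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $h_0$, let $t_0$ be the last time at which the ray has depth $h_0$.
Set $T=ah_0/(a-\eta)$, $h_1=h(p_{t_0+T})\ge h_0$, $W'=W+2L+1$, and $\ell=\exp(e^{\eta_-h_1})$.
Let $J$ start at time $t_0+T$ and end as soon as its length reaches $\ell$ or the depth differs from $h_1$ by $W'$.
Let $t_1$ be $T$ time units after the end of $J$.
The sum in \eqref{wi2} is at most
\begin{align*}
 (2T+2)\exp(-\nu e^{\eta h_0})+(\ell+1)\exp(-\nu e^{\eta(h_1-W')}),
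\end{align*}
which tends to $0$ as $h_0\to\infty$.
By \eqref{cross},
\begin{align*}
 |\Delta f_\phi|\le C\sum_{n>T}e^{\eta n-a(n-h_0)}+C\sum_{n\le T}e^{\eta n-\beta T}+C\sum_ne^{\eta n}Q_n(J).
\end{align*}
The first two sums are bounded, by the choice of $T$.
If the depth changes by $W'$ along $J$, then one end of $J$ is an $n$-cut for any given $n$, and the third sum vanishes.
Otherwise $J$ has length $\ell$, and $Q_n(J)=0$ unless $|n-h_1|\le W'$.
For these $n$, we have $\ln N(2R_n)=o(\ln\ell)$, because $2\gamma(\Gamma)<\eta_-$.
Thus $Q_n(J)\le e^{-\sqrt\ell}$ by \eqref{nocut}, and the third sum is bounded as well.
\end{proof}

\section{Ancona inequalities}\label{secanc}

We treat two situations at the same time.
\begin{enumerate}[label=(\Roman*)]
\item\label{I} $\gamma(\Gamma)<\beta(H)/2$ and $f=f_\phi$ as above.
\item\label{II} $H$ is CAT$(-1)$, $P(o,s)<\infty$, and $f=s\rho+1$. Here we set $\eta=0$, $a=1/2$, and $\beta=1$.
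\end{enumerate}
In both, $f$ satisfies the triangle inequality and \ref{w1}--\ref{w3} with $\Phi=e^{\eta h}\ge1$ in place of $\phi$.
Set
\begin{align*}
 w=e^{-f},\qquad\lambda^{-1}=\sum\nolimits_{x\in X}w(o,x),\qquad\mu=\lambda w|_{X\times X}.
\end{align*}
We view kernels on $X$ as operators on $\ell^2(X)$.
Since $\Gamma$ contains a non-abelian free group, Kesten's theorem \cite[Section 12]{Wo1} gives $\|\mu\|<1$, and $g$ is a bounded operator.
For $p\in H$, the function $w_p=w(.,p)$ on $X$ satisfies
\begin{align}\label{l2}
 \|w_p\|^2\le\sum\nolimits_{x\in X}w(o,x).
\end{align}
Indeed, if $v$ is the restriction of $w_p$ to a finite set, then the triangle inequality gives $\|v\|^4\le\la v,wv\ra\le\lambda^{-1}\|v\|^2$.

A \emph{path} from $x\in H$ to $y\in H$ is a sequence $x=z_0,\dots,z_n=y$ with $n\ge1$ and inner vertices in $X$.
Its \emph{weight} is $\lambda^{n-1}\prod w(z_{i-1},z_i)$.
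The total weight of all such paths is
\begin{align*}
 G(x,y)=w(x,y)+\lambda\la w_x,gw_y\ra.
\end{align*}
On $X\times X$, we have $g=I+\lambda G\asymp G$.
On $X$, we have $G(.,p)=gw_p$, and these functions are uniformly bounded in $\ell^2(X)$.

\begin{lem}\label{count}
Let $x,y,p\in H$ and $\vartheta(z,z')=w(z,p)w(p,z')/w(z,z')\le1$.
Choose a path from $x$ to $y$ with probability proportional to its weight.
Then
\begin{align*}
 \E\Big[\sum\nolimits_i\min\{1,\Theta\vartheta(z_{i-1},z_i)\}\Big]\le C(1+\ln\Theta)
\end{align*}
for all $\Theta\ge1$.
In particular, $G(x,p)G(p,y)\le CG(x,y)$.
\end{lem}

\begin{proof}
Write $\vartheta_i=\vartheta(z_{i-1},z_i)$ and denote the sum by $Z$, so that $\sum\vartheta_i\le Z\le\Theta\sum\vartheta_i$.
Inserting $p$ into one or two steps of the path, we get, for $n\ge1$,
\begin{align*}
 \E\Big[\sum_i\vartheta_i\Big]&=\frac{G(x,p)G(p,y)}{G(x,y)},\\
 \E\Big[\sum_{j-i\ge n}\vartheta_i\vartheta_j\Big]&=\lambda\la w_p,\mu^{n-1}gw_p\ra\,\E\Big[\sum_i\vartheta_i\Big].
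\end{align*}
Now $Z^2\le2nZ+2\Theta^2\sum_{j-i\ge n}\vartheta_i\vartheta_j$ and $\E[Z]^2\le\E[Z^2]$.
Hence $\E[Z]\le2n+C\Theta^2\|\mu\|^{n}$.
Take $n$ of order $1+\ln\Theta$.
The last assertion is the case $\Theta=1$.
\end{proof}

Call a step $(z,z')$ \emph{$T$-close} to $p$ if $(zz')_p\le T$.

\begin{prop}\label{ancona}
If $(xy)_p\le T$, then
\begin{align*}
 G(x,y)\le e^{C_T\Phi(p)}G(x,p)G(p,y).
\end{align*}
Moreover, for any $M>0$ there is a $T'=T'(T,M)$ such that the paths from $x$ to $y$ with no step $T'$-close to $p$ have total weight at most $e^{-M\Phi(p)}G(x,p)G(p,y)$.
\end{prop}

\begin{proof}
For each pair $(z,z')$, choose $q\in[z,z']$ nearest to $p$.
Call $(l,j)=(\lfloor\rho(p,q)\rfloor,\lfloor h(q)\rfloor)$ the \emph{type} of the pair.
Then $|j-h(p)|\le l+2$.
By \ref{w1} and \ref{w2}, $f(z,z')\ge ce^{\eta j}$ and
\begin{align}\label{insert}
 f(z,p)+f(p,z')-f(z,z')\le C\Phi(q)+2f(q,p)\le C(l+1)e^{\eta(j+l)}.
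\end{align}
By \eqref{chain}, the types of the steps of a path from $x$ to $y$ satisfy $\sum_ie^{-\beta l_i}\ge c$, where constants now depend on $T$.
Since $a<\beta$, there is a $c_1>0$ such that, in every such path, some type $(l,j)$ occurs at least $n=\lceil c_1e^{al}\rceil$ times.

Fix $(l,j)$ and suppose that $n\ge2$.
Insert $p$ into the first and the $n$-th step of this type.
The part of the path between these two steps runs in $X$ and contains $n-2$ steps of type $(l,j)$.
Let $K$ be the kernel which sums the $\mu$-probabilities of such parts, and let $B$ be the restriction of $\mu$ to pairs of type $(l,j)$.
Then
\begin{align*}
 K\le\mu^{n-2}g\quad\text{and}\quad K\le g(Bg)^{n-2}.
\end{align*}
In situation \ref{I}, $e^{-f/2}$ is summable, so that $\|B\|\le C\exp(-ce^{\eta j})$.
Use the second bound on $K$ if $e^{\eta j}$ is large, and the first one otherwise.
This gives $\|K\|\le C\exp(-c(n-2)e^{\eta j})$.
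By \eqref{l2} and \eqref{insert}, the paths under consideration have total weight at most
\begin{align*}
 \exp\big(e^{\eta j}(C(l+1)e^{\eta l}-ce^{al})\big)\,G(x,p)G(p,y).
\end{align*}
If $n=1$, then $l$ is bounded, and a single insertion gives the same estimate.

For bounded $l$, the exponent is at most $C\Phi(p)$.
For large $l$, it is at most $-c\Phi(p)e^{(a-\eta)l}$.
Summing over all types proves the first assertion.
Summing over those with $l\ge T'-1$ proves the second.
\end{proof}

Where $\Phi$ is large, Proposition \ref{ancona} is too weak to compare Martin kernels.
The next result takes its place.

\begin{prop}\label{avoid}
In situation \ref{I}, let $x,y\in X$, $p\in H$, and $T\ge0$.
Then the paths from $x$ to $y$ which have an inner vertex $z$ with $(xz)_p,(zy)_p\le T$ have total weight at most $C_Te^{-c_T\Phi(p)}G(x,y)$.
\end{prop}

\begin{proof}
We first prove a weighted estimate of Agmon type for $g$.
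For $n_0\ge0$, write $\phi=\psi+\omega$ with $\omega_n=\phi_n/(1+e^{\sigma(n-n_0)})$.
Both $\psi$ and $\omega$ are admissible, $\omega\ge2\phi^*$, and $\omega_n/\phi_n\to0$.
By Lemma \ref{summable} and dominated convergence, the rows of $\tilde\mu=\lambda e^{-f_\omega}=\mu e^{f_\psi}$ converge in $\ell^1$ to those of $\mu$ as $n_0\to\infty$.
Fix $n_0$ with $\|\tilde\mu\|<1$.
The triangle inequality for $f_\psi$ gives $\mu^n(z,z')\le e^{-f_\psi(z,z')}\tilde\mu^n(z,z')$ for $n\ge1$, and hence
\begin{align}\label{agmon}
 g(z,z')\le Ce^{-f_\psi(z,z')}.
\end{align}

Split a path as in the statement at $z$.
Let $T'$ be as in Proposition \ref{ancona}, with $M=C_T+1$.
The paths for which one of the two parts has no step $T'$-close to $p$ have total weight at most
\begin{align*}
 2\lambda e^{-\Phi(p)}G(x,p)G(p,y)\sum\nolimits_zG(z,p)^2\le Ce^{-\Phi(p)}G(x,y),
\end{align*}
by Lemma \ref{count}.
All other paths have two steps which are $T'$-close to $p$.
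Their total weight is at most $\sum_{x',y'}g(x,x')K(x',y')g(y',y)$, where
\begin{align*}
 K(x',y')=\lambda\sum w(x',z)g(z,z')w(z',y')
\end{align*}
and the sum is over all $z,z'\in X$ with $(x'z)_p,(z'y')_p\le T'$.
We compare $K(x',y')$ with the direct jump from $x'$ to $y'$.

By hyperbolicity, one of $(zz')_p$ and $(zy')_p$ is at most $T'+\kappa$.
Apply \ref{w4} to $(x',z,z')$ or $(x',z,y')$, respectively.
Together with the triangle inequality, this yields
\begin{align*}
 f_\psi(x',z)+f_\psi(z,z')+f_\psi(z',y')\ge f_\psi(x',y')+c\psi(p).
\end{align*}
By \ref{w2} and the triangle inequality,
\begin{align*}
 f_\omega(x',z)+f_\omega(z',y')\ge f_\omega(x',y')+f_\omega(z,p)+f_\omega(z',p)-C\omega(p).
\end{align*}
Add these inequalities and note that $c\psi(p)-C\omega(p)\ge c'\Phi(p)-C'$.
The sum $\sum_ze^{-f_\omega(z,p)}$ is bounded, by the argument for \eqref{l2} with $f_\omega/2$ in place of $f$.
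With \eqref{agmon}, we obtain
\begin{align*}
 K(x',y')\le Ce^{-c'\Phi(p)}w(x',y').
\end{align*}
On the other hand, \ref{w2} and \eqref{l2} give $K(x',y')\le e^{C\Phi(p)}w(x',p)w(p,y')$.
Therefore
\begin{align*}
 K(x',y')\le Ce^{-c'\Phi(p)}w(x',y')\min\{1,e^{C\Phi(p)}\vartheta(x',y')\}.
\end{align*}
By Lemma \ref{count}, the total weight in question is at most $C\Phi(p)e^{-c'\Phi(p)}G(x,y)$.
\end{proof}

\section{Martin boundaries}\label{secmar}

We stay in situation \ref{I} or \ref{II}.
Fix $\xi\in\Lambda_\Gamma$ with its ray $(p_t)$.
By \ref{w3},
\begin{align*}
 e_\xi(x)=\lim_{y\to\xi}w(x,y)/w(o,y)
\end{align*}
defines a positive function on $X$.
Let $\mathcal K_\xi$ be the set of pointwise limits of sequences $k(.,y_n)$ with $y_n\in X$ and $y_n\to\xi$.

\begin{lem}\label{bhp}
The following assertions hold, where $x,y,z\in X$.
\begin{enumerate}
\item\label{b1} For any neighborhood $U$ of $\xi$, we have $k(z,y)\le C_Ug(z,o)$ for all $z\notin U$ and all $y$ close to $\xi$.
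\item\label{b2} There is a $C=C(\xi)$ such that $u\le Cu'$ and $u\le Cge_\xi$ for all $u,u'\in\mathcal K_\xi$.
\item\label{b3} $k(x,y)/g(x,o)\to\infty$ as $x,y\to\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{b1}, $(zy)_o$ is bounded, and Proposition \ref{ancona} applies with $p=o$.
For \eqref{b2}, it suffices to find functions $v_j\le Cge_\xi$ such that $k(x,y)\asymp v_j(x)$, with uniform constants, whenever $j$ is large in terms of $x$ and $y$ is close to $\xi$ in terms of $j$.

Suppose first that $\Phi$ is bounded on a sequence of points $q_j\to\xi$ of the ray.
By Lemma \ref{count} and Proposition \ref{ancona}, $v_j=G(.,q_j)/G(o,q_j)$ has the second property.
For $y$ close to $\xi$, we have $w(o,y)\le Cw(o,q_j)w(q_j,y)$, whereas $w(z,y)\ge w(z,q_j)w(q_j,y)$ for all $z$.
Thus $w_{q_j}\le Cw(o,q_j)e_\xi$, and applying $g$ gives $v_j\le Cge_\xi$.
Furthermore, for $x,y$ close to $\xi$,
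\begin{align*}
 G(x,o)G(o,y)\le CG(o,q_j)^2G(x,q_j)G(q_j,y)\le CG(o,q_j)^2G(x,y).
\end{align*}
Since $w_{q_j}\to0$ weakly in $\ell^2(X)$, we have $G(o,q_j)\to0$, and \eqref{b3} follows.

Suppose now that $\Phi(p_t)\to\infty$.
Then we are in situation \ref{I}.
Let $[t_0,t_1]$ be the $j$-th interval from Lemma \ref{window}, and set $X^-=\{\tau\le t_0\}$ and $X^+=\{\tau\ge t_1\}$.
Let $g^-$ be the Green kernel of the walk killed upon leaving $X^-$.
Let $\tau(x)\le t_0-T_0$ and $\tau(y)\ge t_1+T_0$.
By \ref{h4}, Proposition \ref{avoid} applies with $p=p_t$ to the vertices $z$ with $\tau(z)=t\in[t_0,t_1]$.
By Lemma \ref{window}\eqref{wi2}, for large $j$ the paths from $x$ to $y$ inside $X^-\cup X^+$ carry at least half of the weight.
Decomposing at the first exit from $X^-$, we get
\begin{align*}
 \tfrac12G(x,y)\le\sum_{z\in X^-,\,z'\in X^+}g^-(x,z)w(z,z')g(z',y)\le G(x,y).
\end{align*}
By Lemma \ref{window}\eqref{wi1}, $w(z,z')\asymp e_\xi(z)w(o,z')$ in this sum, which therefore factors.
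Hence we may take $v_j=g^-e_\xi/g^-e_\xi(o)$, where $g^-e_\xi(o)\ge1$.

Finally, the paths from $x\ne o$ to $y\ne o$ which visit $o$ have total weight $\lambda G(x,o)G(o,y)/g(o,o)$.
For $x,y$ close to $\xi$, this is at most $Ce^{-c\Phi(p_t)}G(x,y)$, by Proposition \ref{avoid} with $z=o$.
Since $t$ is arbitrary, \eqref{b3} follows.
\end{proof}

\begin{thm}\label{martin}
In both situations, $\mu$ has Martin boundary $\Lambda_\Gamma$.
If $ge_\xi(o)=\infty$, then $k(.,\xi)$ is minimal harmonic.
Otherwise it is the potential $ge_\xi/ge_\xi(o)$.
\end{thm}

\begin{proof}
Let $u=\lim k(.,y_n)\in\mathcal K_\xi$ and $x\in X$.
For $y_n\ne x,o$, we have $\sum_z\mu(o,z)k(z,y_n)=1$ and
\begin{align*}
 k(x,y_n)-e_\xi(x)=\sum\nolimits_z\big(\mu(x,z)-e_\xi(x)\mu(o,z)\big)k(z,y_n).
\end{align*}
On a small neighborhood $U$ of $\xi$, the bracket is bounded in modulus by an arbitrarily small multiple of $\mu(o,z)$.
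Hence the contribution of $U$ is uniformly small.
The same holds with $u$ in place of $k(.,y_n)$, since $\mu u(o)\le1$.
Outside $U$, Lemma \ref{bhp}\eqref{b1} allows dominated convergence.
We conclude that
\begin{align*}
 u-\mu u=be_\xi,\qquad b=1-\mu u(o)\ge0.
\end{align*}
In particular, $u=bge_\xi+\lim\mu^nu$.

If $ge_\xi(o)<\infty$, then $ge_\xi$ is finite everywhere, and Lemma \ref{bhp}\eqref{b2} gives $\mu^nu\le C\mu^nge_\xi\to0$.
Thus $\mathcal K_\xi$ consists of $ge_\xi/ge_\xi(o)$ alone.

If $ge_\xi(o)=\infty$, then $b=0$, and all $u\in\mathcal K_\xi$ are harmonic.
Consider the chain from $o$ with transition probabilities $\mu(x,y)u(y)/u(x)$.
Its expected number of visits to the complement of a neighborhood $U$ of $\xi$ is
\begin{align*}
 \sum\nolimits_{z\notin U}g(o,z)u(z)\le C_U\sum\nolimits_zg(o,z)^2<\infty.
\end{align*}
Hence it converges to $\xi$ almost surely.
By the Martin convergence theorem \cite[Chapter 7]{Wo2}, the kernels $k(.,y)$ converge to a minimal harmonic function along almost every one of its sample paths.
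Thus $\mathcal K_\xi$ contains a minimal harmonic function, and by Lemma \ref{bhp}\eqref{b2} it contains nothing else.

We have shown that $k(.,y)$ has a limit $k(.,\xi)$ as $y\to\xi$, for every $\xi\in\Lambda_\Gamma$.
Therefore the identity of $X$ extends to a continuous map from $X\cup\Lambda_\Gamma$ to the Martin compactification.
By compactness, this map is surjective.
As $x\to\xi$, the quotient $k(x,\xi)/g(x,o)$ tends to infinity, whereas $k(x,\xi')/g(x,o)$ stays bounded for $\xi'\ne\xi$, by Lemma \ref{bhp}\eqref{b3} and \eqref{b1}.
Hence the map is injective, and it is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mu$ as in situation \ref{I}.
It is symmetric, has full support, and has Martin boundary $\Lambda_\Gamma$.
Since $e^{-f/2}$ is summable, $\mu$ has finite entropy.
By \ref{w1}, $f\ge cA\rho$ with $c$ independent of $A$.
Choosing $A\ge2\alpha/c$, we obtain the exponential moment.
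\end{proof}

\section{Harmonic boundary points}\label{secharm}

\begin{proof}[Proof of Theorem \ref{poincare}]
We are in situation \ref{II}.
Set $V_j=\|w_{p_j}\|^2$, so that $V_j\asymp P(p_t,2s)$ for $|t-j|\le1$.
By Theorem \ref{martin}, it remains to show that $ge_\xi(o)<\infty$ if and only if $\sum V_j<\infty$.

By \ref{h3}, $\sum_jw(z,p_j)^2\asymp w(z,p_{\tau(z)})^2\asymp w(o,z)e_\xi(z)$.
Therefore
\begin{align}\label{wiener}
 \sum\nolimits_jV_j\asymp\mu e_\xi(o)\le ge_\xi(o).
\end{align}
Conversely, suppose that $\sum V_j<\infty$, and set
\begin{align*}
 b_j=\frac{G(o,p_j)}{w(o,p_j)}=\sum_zg(o,z)\frac{w(z,p_j)}{w(o,p_j)}.
\end{align*}
Group the terms according to $i=\min\{\tau(z),j\}$.
By \ref{h3} and Proposition \ref{ancona},
\begin{align*}
 g(o,z)\le CG(o,p_i)G(p_i,z),\qquad\frac{w(z,p_j)}{w(o,p_j)}\le C\frac{w(z,p_i)}{w(o,p_i)}.
\end{align*}
Since $\la gw_{p_i},w_{p_i}\ra\le CV_i$, we get $b_j\le C\sum_{i\le j}V_ib_i$.
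Choose $j_0$ with $C\sum_{i>j_0}V_i\le1/2$.
Then $\max_{i\le j}b_i\le2C\sum_{i\le j_0}V_ib_i$ for all $j$.
By Fatou's lemma, $ge_\xi(o)\le\liminf b_j<\infty$.
\end{proof}

At a radial limit point, $V_j$ does not tend to $0$, and $k(.,\xi)$ is harmonic.
If some horoball at $\xi$ misses the orbit, then $e_\xi$ is bounded, and $k(.,\xi)$ is a potential by \eqref{wiener}.
For geometrically finite groups, the harmonic points are therefore exactly the radial ones.

\section{Optimality of the growth rate}\label{secsharp}

The obstruction below plays exponential growth against slow variation of the Green kernel, as in \cite{AK,Po}.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\Pi$ be the fundamental group of a closed hyperbolic surface, acting on the hyperbolic plane $(Y,ds^2)$.
Then $B=\R\times Y$ with the metric $dt^2+e^{-2t}ds^2$ is a Hadamard manifold of curvature at most $-1$.
The product of $\R$ with a geodesic of $Y$ is a totally geodesic hyperbolic plane.
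Hence $(0,y)$ and $(0,y')$ have distance $2\arsinh(d_Y(y,y')/2)$.
It follows that the orbit of $o=(0,y)$ under $\Pi$ has a single limit point $\xi$, and that its counting function satisfies $\ln N_\Pi(R)\asymp e^{R/2}$ for large $R$.

Attach a loop of length one to $\Pi\backslash B$ at the image of $o$, and let $H$ be the universal covering space.
It is a proper CAT$(-1)$ space, on which $\Gamma=\Pi*\Z$ is discrete and non-elementary.
A geodesic of length at most $R$ between orbit points consists of at most $R$ unit edges and at most $R+1$ segments in copies of $B$.
There are at most $C^{R+1}$ choices for the orientations of the edges and the integer parts $n_i$ of the lengths of the segments.
Since $\sum(e^{n_i/2}-1)\le e^{R/2}$, each choice accounts for at most $\prod N_\Pi(n_i+1)\le\exp(Ce^{R/2})$ elements.
Thus $\gamma(\Gamma)=1/2$.

Suppose that an irreducible random walk $\mu$ on $\Gamma$ has Martin boundary $\Lambda_\Gamma$, and write $g(y)=g(o,y)$.
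For $x\in\Pi$, we then have
\begin{align*}
 g(x^{-1}y)/g(y)\to\chi(x):=k(x,\xi)\quad\text{as $y\to\infty$ in $\Pi$.}
\end{align*}
Hence $\chi$ is a positive character of $\Pi$, and the function $v(y)=\chi(y)g(y)$ satisfies $v(x^{-1}y)/v(y)\to1$.
Applying this to a finite generating set of $\Pi$ with word length $|.|$, we get $v(y)\ge c_\nu e^{-\nu|y|}$ for every $\nu>0$.
Since $\Pi$ has exponential growth,
\begin{align*}
 \sum_{n\ge0}(n+1)\mu^n(o,o)=\sum_{y\in\Gamma}g(y)g(y^{-1})\ge\sum_{y\in\Pi}v(y)v(y^{-1})=\infty.
\end{align*}
But return probabilities of irreducible random walks on non-amenable groups decay exponentially \cite[Section 12]{Wo1}, a contradiction.
Finally, $\beta(H)\ge1$ since $H$ is CAT$(-1)$, and $\beta(H)\le1$ by Theorem \ref{main}.
\end{proof}

\end{document}
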